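\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,times,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\Hom}{\operatorname{Hom}}
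\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title{BPS invariants and the movable cone\\ of a Calabi-Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the curve classes with a nonzero BPS (Gopakumar-Vafa) invariant on a projective Calabi-Yau threefold behave like the positive roots of a Kac-Moody algebra. If the complex structure is general, they span the Mori cone, their Tits cone is the movable cone up to closure, and the chambers they cut out in it are the ample cones of the minimal models. For every complex structure, the BPS classes of large degree span a cone containing the interior of the cone of movable curves. This proves all-genus, convex hull versions of predictions made in connection with the weak gravity conjecture. We assume neither abundance nor any finiteness property of the cones.
\end{abstract}

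\section{Introduction}\label{sec:intro}

Let $X$ be a Calabi-Yau threefold, by which we mean a smooth complex projective threefold with $K_X\cong\O_X$ and $H^1(\O_X)=0$. Let $N^1$ and $N_1$ be $H^2(X,\Z)$ and $H_2(X,\Z)$ modulo torsion. The BPS invariants $n_{g,\beta}$ of Gopakumar and Vafa \cite{GV} are defined for $0\ne\beta\in N_1$ in terms of the Gromov-Witten invariants $N_{g,\beta}$ by
\begin{equation}\label{eq:GV}
\sum_{g,\beta}N_{g,\beta}\,u^{2g-2}Q^\beta=\sum_{g,\beta}n_{g,\beta}\sum_{k\ge1}\frac1k\Big(2\sin\frac{ku}{2}\Big)^{2g-2}Q^{k\beta}.
\end{equation}
They are integers \cite{IP}, and for fixed $\beta$ they vanish for large $g$ \cite{DIW}. This paper is about the set of \emph{BPS classes}
\[
\Delta=\Delta(X)=\{\beta\in N_1 : n_{g,\beta}\ne0\text{ for some }g\}.
\]
Every BPS class is effective. Since the invariants are virtual counts, it is much harder to bound $\Delta$ from below.

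For certain local threefolds the answer is given by a root system. Bryan and Gholampour \cite{BG} proved that on $G\text{-Hilb}(\C^3)$, for a finite group $G\subset SO(3)$, the classes with a nonzero genus 0 invariant are the nonzero images of the positive roots of an ADE root system. For flopping contractions, related results are due to Bryan, Katz and Leung \cite{BKL} and to Nabijou and Wemyss \cite{NW}. On a projective threefold there is no root system to appeal to, but the basic cones of a root system can still be defined. In particular, imitating \cite[Proposition 3.12]{Kac}, we define the \emph{Tits cone}
\[
T(X)=\{A\in N^1_\R : A\cdot\beta\ge0\text{ for all but finitely many }\beta\in\Delta\}.
\]

Let $\Mov(X)\subset N^1_\R$ be the closure of the cone of movable divisors. This cone and the nef cone can jump in families \cite{Wi1}, whereas $\Delta$ is deformation invariant, so they should be compared for a general complex structure. We say that $X$ is \emph{general} if
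\[
H^3(X,\Q)\cap\big(H^{2,1}\oplus H^{1,2}\big)=0 .
\]
For any $X$, this holds off a countable union of proper analytic subsets of the deformation space. Indeed, the holomorphic 3-form and its first derivatives span $H^{3,0}\oplus H^{2,1}$, so no nonzero rational class stays orthogonal to that form.

Our main result is the following.

\begin{thm}\label{thm:cones}
Let $X$ be a general Calabi-Yau threefold.
\begin{enumerate}[(i)]
\item The closed convex cone spanned by $\Delta$ is the Mori cone $\overline{NE}(X)$.
\item The closure of $T(X)$ is $\Mov(X)$.
\item The hyperplanes $\beta^\perp$, $\beta\in\Delta$, are locally finite in the interior of $\Mov(X)$. The chambers they cut out there are the ample cones of the minimal models of $X$.
\end{enumerate}
\end{thm}

Dually, (ii) says that the \emph{infinity cone}, the intersection of the closed cones spanned by the cofinite subsets of $\Delta$, is the dual of $\Mov(X)$.

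Wilson \cite{Wi2,Wi3} computed Gromov-Witten invariants attached to the faces of the nef cone that give flops or contract a divisor to a curve. The main difficulty in Theorem \ref{thm:cones} is the part of the boundary that consists of classes of volume zero. There we have no birational contraction, and a priori not even a rational class. This part is handled by the next theorem, which needs no generality assumption.

\begin{thm}\label{thm:wgc}
On any Calabi-Yau threefold, every class in $T(X)$ is pseudo-effective.
\end{thm}

By the duality theorem of \cite{BDPP}, this means that every class in the interior of the cone of movable curves is a non-negative combination of BPS classes of arbitrarily large degree.

Statements of this kind were predicted in physics. Alim, Heidenreich and Rudelius \cite{AHR} argued that the movable curve classes are charges of BPS black holes in $M$-theory on $X$. The weak gravity conjecture then requires that they be generated by charges of BPS particles, as in Theorem \ref{thm:wgc}. Gendler, Heidenreich, McAllister, Moritz and Rudelius \cite[\S3]{GHMMR} proposed descriptions of the cone spanned by the BPS classes and of the infinity cone, and used them to compute movable cones. Theorem \ref{thm:cones} proves a version of their proposal which differs from it in two ways. First, they use only genus 0. Higher genus is necessary in our generality, since all genus 0 invariants of the Enriques Calabi-Yau threefold vanish \cite{MP}. Second, they span the infinity cone by the rays that individually carry infinitely many BPS classes. We make no claim about individual rays. In particular we do not prove the stronger tower and lattice conjectures of \cite{AHR,VWX}.

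Wilson \cite{Wi2} proved that general Calabi-Yau threefolds which are symplectic deformations of each other have the same K\"ahler cone. Theorem \ref{thm:cones} extends this to arbitrary symplectic forms.

\begin{cor}\label{cor:symp}
Let $\omega$ be a K\"ahler form on a Calabi-Yau threefold $X$. The classes of the symplectic forms that can be joined to $\omega$ by a path of symplectic forms are exactly the K\"ahler classes of a general small deformation of $X$.
\end{cor}

We obtain curves from surfaces. Let $H$ be ample. A pure two dimensional sheaf has slope $H\cdot\ch_2/H^2\cdot\ch_1$. Let $J(\gamma)\in\Q$ be the Joyce-Song invariant \cite{JS} counting slope semistable sheaves with Chern character $\gamma=(0,D,\beta,m)$, where $D\neq0$. We call $D\in N^1$ a \emph{BPS divisor} for $H$ if $J(0,D,\beta,m)\ne0$ for some $\beta$ and $m$.

\begin{thm}\label{thm:key}
Let $X$ be any Calabi-Yau threefold and let $D$ be a BPS divisor for $H$. Then $A\cdot D\cdot H\ge0$ for all $A\in T(X)$.
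\end{thm}

The link between two dimensional sheaves and curve counts is wall-crossing in tilt stability, developed by Toda \cite{To1}, Feyzbakhsh and Thomas \cite{FT0,FT1}, Feyzbakhsh \cite{Fe} and Alexandrov et al.\ \cite{AFKPS}. One expects a BPS divisor $D$ to contribute to curve classes near $kD\cdot H$ for large $k$. But smaller divisors contribute to the same classes, and we have to exclude cancellation. To do so we regard the wall-crossing formula as an operator acting on the twists of the stable pair series by all line bundles at once. These twists are sufficiently independent that the operator can be recovered from them by Cramer's rule, and this transfers the positivity of $A$ from curves to surfaces.

Theorems \ref{thm:cones} and \ref{thm:wgc} are deduced from Theorem \ref{thm:key} in \S\ref{sec:cones}. The wall-crossing is set up in \S\ref{sec:wall}, and Theorem \ref{thm:key} is proven in \S\ref{sec:key}. We use two recent results: Pardon's proof of the MNOP conjecture \cite{Pa}, and, only for Lemma \ref{lem:ample}, the Bogomolov-Gieseker inequality of Li, Liu, Perry and Zhao \cite{LLPZ}.

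\section{Proof of Theorems \ref{thm:cones} and \ref{thm:wgc}}\label{sec:cones}

In this section we assume Theorem \ref{thm:key}. We use the following standard facts \cite{Ko,Ka,BCHM}. The minimal models of $X$ are Calabi-Yau threefolds, and they are connected by finite sequences of flops of extremal rays. Flops preserve $N^1$, the volume function, the movable cone and the Hodge structure on $H^3(X,\Q)$. In particular they preserve generality. Each class in the interior of $\Mov(X)$ is nef on some minimal model. Inside the big cone, the nef cone is locally rational polyhedral, and its facets are dual to extremal rays with small or divisorial contractions. Finally, the minimal model program can be run for a big rational class $L$. Taking a terminal model of the outcome, we get a minimal model of $X$ on which
\begin{equation}\label{eq:zariski}
L=P+N,\qquad P\text{ nef},\quad N\text{ effective},\quad \vol(L)=P^3 .
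\end{equation}

\begin{lem}\label{lem:flop}
Let $X\dashrightarrow X^+$ be the flop of an extremal ray $R$. Then $\Delta(X)\cap R$ is finite and nonempty, and $\Delta(X)\setminus R=\Delta(X^+)\setminus(-R)$. Hence $T(X)$ and the set of hyperplanes $\beta^\perp$ are the same for all minimal models.
\end{lem}

\begin{proof}
A neighborhood of the flopping curves can be deformed so that they break up into a nonempty finite set of disjoint $(-1,-1)$-curves. The BPS classes on $R$ are the classes of these curves \cite{Wi3,BKL}. The second assertion is the flop formula \cite{LR}; see also \cite{To2}.
\end{proof}

We need two supplies of BPS divisors. The proof of the first lemma is postponed to \S\ref{sec:wall}.

\begin{lem}\label{lem:ample}
If $H$ is very ample and $k$ is large and even, then $kH$ is a BPS divisor for $H$.
\end{lem}

\begin{lem}\label{lem:exceptional}
Suppose $X$ is general, and the contraction $\varphi:X\to\overline X$ of an extremal ray $R$ has an exceptional divisor $E$. Then $E$ is a BPS divisor for every $H$, and every $A\in T(X)$ is non-negative on $R$.
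\end{lem}

\begin{proof}
The divisor $E$ is prime, and $C=\varphi(E)$ is a point or a smooth curve \cite{Wi2}. Suppose it is a curve, and let $f$ be a general fiber of $E\to C$. For $\alpha\in H^1(C,\Q)$ let $\lambda(\alpha)\in H^3(X,\Q)$ be Poincar\'e dual to $\varphi^*\alpha\cap[E]$. This is the Gysin image of a class of degree one on a resolution of $E$. So it lies in $H^{2,1}\oplus H^{1,2}$ and must vanish. On the other hand
\[
\int_X\lambda(\alpha)\lambda(\alpha')=(E\cdot f)\int_C\alpha\alpha',
\]
and $E\cdot f<0$. Hence $C\cong\mathbb P^1$.

In both cases Kawamata-Viehweg vanishing for $\O_X$ and $\O_X(-E)$ gives $R\varphi_*\O_E=\O_C$. Thus $H^1(\O_E)=H^2(\O_E)=0$. Let $M$ be an ample class if $C$ is a point, and the pullback of an ample class on $\overline X$ otherwise. Then $M$ is nef and $E\cdot M$ spans $R$, so $E^2\cdot M<0$.

Let $F$ be a pure sheaf with $\ch(F)=\ch(\O_E)$. Since $E$ is covered by curves on which it is negative, it is the only effective divisor in its numerical class. So $F$ is a torsion free sheaf of rank one on $E$. A nonzero map $F\to\omega_E=\O_E(E)$ would have a cokernel of dimension at most one and of class $E^2$, contradicting $E^2\cdot M<0$. Hence $H^2(F)=0$. As $\chi(F)=1$, there is a nonzero map $\O_E\to F$, and it is an isomorphism because the Chern characters agree. Moreover $\Ext^1(\O_E,\O_E)=0$, since $H^1(\O_E)=H^0(\omega_E)=0$. The moduli space is therefore a reduced point and $J(\ch\O_E)=1$.

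By Theorem \ref{thm:key}, $A\cdot E\cdot H\ge0$ for all ample $H$, and so $A\cdot E\cdot M\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wgc}]
Let $A\in T(X)$. By Theorem \ref{thm:key} and Lemmas \ref{lem:flop} and \ref{lem:ample}, we have $A\cdot P^2\ge0$ for every ample class $P$ on every minimal model, and hence for every nef class.

The volume is $C^1$ on the big cone, and its derivative in the direction $A$ at a nef and big class $P$ is $3P^2\cdot A$ \cite{BFJ}. For $L$ as in (\ref{eq:zariski}) we have $\vol(L+tA)\ge\vol(P+tA)$ for all $t$, with equality at $t=0$. So the two sides have the same derivative at $t=0$, and it is non-negative. By continuity, the derivative of the volume in the direction $A$ is non-negative on the whole big cone. The volume is continuous and vanishes on the boundary of that cone, so $H+tA$ is big for all $t\ge0$. Thus $A$ is pseudo-effective.
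\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
(i) We must show that a class $A$ which is non-negative on $\Delta$ is nef. By Theorem \ref{thm:wgc}, after adding an arbitrarily small ample class we may assume that $A$ is big and rational. If $A$ is not nef, it is negative on an extremal ray with a small or a divisorial contraction. The first case contradicts Lemma \ref{lem:flop} and the second contradicts Lemma \ref{lem:exceptional}.

(ii) By Lemma \ref{lem:flop}, $T(X)$ contains the nef cones of all minimal models, and hence the interior of $\Mov(X)$. Conversely let $A\in T(X)$. As before we may assume that $A$ is big and rational. By Lemma \ref{lem:exceptional} the minimal model program for $A$ consists of flops only. So $A$ is nef on a minimal model and lies in $\Mov(X)$.

(iii) A point of the interior of $\Mov(X)$ lies in the interior of a simplex with vertices in $T(X)$, and only finitely many $\beta^\perp$ meet the interior of that simplex. By Lemma \ref{lem:flop} no $\beta^\perp$ meets the ample cone of a minimal model. Now suppose that $A$ is in the interior of $\Mov(X)$, and is nef but not ample on some model. Then $A$ vanishes on an extremal ray $R$ of that model. By (ii) and Lemma \ref{lem:exceptional}, a divisorial ray is strictly positive on the interior of $\Mov(X)$. So $R$ is a flopping ray and contains a BPS class. Thus the complement of the hyperplanes is the disjoint union of the ample cones.
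\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symp}]
Let $X_t$ be a general small deformation. Gromov-Witten invariants are constant along a path of symplectic forms, so the classes in question are positive on $\Delta$. They form an open set, so by Theorem \ref{thm:cones}(i) they are K\"ahler on $X_t$. Conversely, $X_t$ has a K\"ahler form close to $\omega$, and its K\"ahler forms make up a convex set.
\end{proof}

\section{Wall-crossing}\label{sec:wall}

From now on $X$ is arbitrary. We fix $H$, and we may assume that it is very ample. For an object or a Chern character we write
\[
a=H^2\cdot\ch_1,\qquad d=H\cdot\ch_2,\qquad a_b=a-bH^3\rk .
\]
We also write $a(D)=H^2\cdot D$ for $D\in N^1$, and $\O(j)=\O_X(jH)$.

Let $U=\{(b,w)\in\R^2:w>b^2/2\}$. Tilt stability at $(b,w)\in U$ is defined on the tilt of $\operatorname{Coh}(X)$ at Mumford slope $a/(H^3\rk)=b$, by the slope function
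\[
\nu_{b,w}=(d-wH^3\rk)/a_b ,
\]
which is $+\infty$ if $a_b=0$. In nonzero rank, $\nu_{b,w}$ is the gradient of the line from $(b,w)$ to the point $\Pi=(a,d)/(H^3\rk)$. We use the following results. The first three do not depend on an inequality for $\ch_3$; see \cite[\S2]{Fe} and \cite[\S2]{LLPZ} for summaries.

\begin{enumerate}[(T1)]
\item Walls are locally finite, and each $\O(j)$ is stable up to shift. Suppose $E$ is semistable of finite slope $t$ at $(b,w)$, and let $\ell$ be the line of gradient $t$ through this point. Then $E$ and its semistable factors are semistable of slope $t$ along all of $\ell\cap U$. If this segment lies over the interval $(b_1,b_2)$, then the Harder-Narasimhan Mumford slopes of $\cH^{-1}(E)$ are at most $b_1$, and those of $\cH^0(E)$ are at least $b_2$.
\item Fix a class with $a_b>0$ and let $w\gg0$. In rank $0$, the semistable objects are the slope semistable sheaves. In rank $-1$ they are stable, and they are the objects $L\otimes I^\vee[1]$ with $L$ a line bundle and $I$ a stable pair \cite{To1,FT1}. If $c_1(L)=c$ and the pair has class $\beta$ and Euler characteristic $n$, this object has Chern character $e^c(-1,0,\beta,-n)$.
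\item There are Joyce-Song invariants counting semistable objects of finite slope, and they satisfy the Joyce-Song wall-crossing formula \cite[\S4]{FT0}.
\item There is a constant $C_0=C_0(X,H)$ such that a $\nu_{0,w}$-semistable object of class $(0,D,0,m)$ with $a(D)>0$ has $m\le(w/3+C_0)\,a(D)$. This is a special case of \cite[Theorem 1.1]{LLPZ}.
\end{enumerate}

If $E$ is as in (T1) and $G$ is the torsion subsheaf of $\cH^0(E)$, then
\begin{equation}\label{eq:ends}
\begin{aligned}
a_{b_1}(E)&\ge(b_2-b_1)H^3\rk\cH^0(E)+a(G),\\
a_{b_2}(E)&\ge(b_2-b_1)H^3\rk\cH^{-1}(E)+a(G).
\end{aligned}
\end{equation}
Also, no nonzero sheaf of dimension at most one is a subobject of $E$. It follows that $\cH^{-1}(E)$ is reflexive.

The proof of Lemma \ref{lem:ample} adapts the arguments of \cite{To1} and \cite[\S3]{Fe} to the error term in (T4).

\begin{proof}[Proof of Lemma \ref{lem:ample}]
Let $F$ be a slope semistable sheaf of class
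\[
\gamma=e^{kH/2}-e^{-kH/2}=(0,kH,0,k^3H^3/24).
\]
Set $b=0$ and decrease $w$. By (T4), $F$ is destabilized at some $w\ge k^2/8-3C_0$, by a subobject $F_+$ of rank $r>0$ with quotient $F_-$. The wall is horizontal and lies over $(-\alpha,\alpha)$, where $\alpha=\sqrt{2w}\ge k/2-O(1/k)$. We have
\[
a_\alpha(F_+)+a_{-\alpha}(F_-)=(k-2r\alpha)H^3<1,
\]
and both summands are non-negative. So $r=1$. By (\ref{eq:ends}), $F_+$ is a torsion free sheaf. On a higher wall for $F_-$ we would still have $a_{b_1}(F_-)<1$, so by (\ref{eq:ends}) all the factors would have negative rank. Hence there is no such wall, and (T2) applies to $F_-$. Therefore
\[
\ch F_+=e^{x+kH/2}(1,0,-\beta_+,-n_+),\qquad \ch F_-=e^{x-kH/2}(-1,0,\beta_-,-n_-),
\]
where $x\in N^1$, and $(\beta_\pm,n_\pm)$ are the invariants of a subscheme and of a stable pair.

The two summands above are $\pm H^2\cdot x+(k/2-\alpha)H^3$, so $H^2\cdot x=0$. By the Hodge index theorem $H\cdot x^2\le0$. The equations $\nu_{0,w}(F_\pm)=0$ now give $H\cdot\beta_\pm\le3C_0H^3$. So $\beta_\pm$ lie in a finite set and $n_\pm$ are bounded below, independently of $k$. Comparing $\ch_2$ and $\ch_3$ with $\gamma$ gives
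\[
kH\cdot x=\beta_+-\beta_-,\qquad \tfrac k2H\cdot(\beta_++\beta_-)+n_++n_-=0 .
\]
For large $k$ the second equation forces $\beta_\pm=0$ and then $n_\pm=0$. The first gives $x=0$ by hard Lefschetz. Thus $F=L\otimes\O_Y$, where the line bundle $L$ has class $kH/2$ and the divisor $Y$ has class $kH$.

Conversely each such sheaf is stable. Indeed $\O_Y$ has slope $-k/2$, while for a divisor $0<Y'<Y$ the Hodge index theorem shows that $\O_{Y'}$ has slope at least $-a(Y')/2H^3>-k/2$. By Kodaira vanishing, $L$ is determined by $L|_Y$, and $\Ext^1(\O_Y,\O_Y)=H^0(\O_Y(Y))$. So the moduli space is a nonempty disjoint union of projective spaces, all of dimension $\chi(\O(k))-1$. Hence $J(\gamma)\ne0$.
\end{proof}

We now introduce generating series. Let $\cR$ be the ring of series with rational coefficients in the monomials $Q^\beta y^m$, where $\beta\in\frac12N_1$ and $m\in\frac16\Z$, satisfying two conditions. The \emph{degrees} $d=H\cdot\beta$ of the terms are bounded below, and for each $C$ only finitely many terms have $d\le C$ and $m\ge-C$. The \emph{leading part} of a nonzero series consists of the terms with the largest $m$ among those of least degree. It is a Laurent polynomial and is multiplicative, so $\cR$ is a domain. For $D\in N^1$ let $\partial_D$ be the derivation multiplying $Q^\beta y^m$ by $D\cdot\beta$.

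Let $P_{n,\beta}$ be the stable pair invariants \cite{PT}. By \cite{Pa}, their generating series is the exponential of (\ref{eq:GV}) under $y=e^{-iu}$. Since $n_{g,\beta}$ is an integer which vanishes for $g\gg0$, this means that
\begin{equation}\label{eq:product}
Z:=\sum_{n,\beta}P_{n,\beta}\,Q^\beta(-y)^{-n}=\prod_{\beta\in\Delta}\prod_{j\in\Z}(1-y^{-j}Q^\beta)^{e_{j,\beta}},
\end{equation}
where the integer $e_{j,\beta}$ is $0$ for $j\ll0$ and is $j\,n_{0,\beta}$ for $j\gg0$.

Tensoring with $\O(1)$ preserves both $J(0,D,\beta,m)$ and $m-d^2/2a$. So boundedness of semistable sheaves \cite[\S3.3]{HL} gives constants $C_D$ with
\begin{equation}\label{eq:bog}
J(0,D,\beta,m)\ne0\ \Longrightarrow\ m\le \frac{d^2}{2a(D)}+C_D .
\end{equation}
It also shows that for fixed $D$, $d$ and $m$, only finitely many $\beta$ occur.

The Joyce-Song formula lives in the Lie algebra with bracket
\[
[\lambda^u,\lambda^v]=(-1)^{\chi(u,v)}\chi(u,v)\lambda^{u+v}.
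\]
Choose signs $\sigma(v)$ with $\sigma(u+v)=(-1)^{\chi(u,v)}\sigma(u)\sigma(v)$. We can take $\sigma=1$ on the classes with $\ch_0=\ch_1=0$, as these form a saturated isotropic sublattice. In the basis $x_v=\sigma(v)\lambda^v$ the sign in the bracket disappears.

We record a formal sum of rank $-1$ basis elements as a vector $f=(f_c)_{c\in N^1}$, letting $x_{(-1,-c,\beta,m)}$ contribute $Q^\beta y^m$ to $f_c$. By Riemann-Roch, the bracket with $x_\gamma$, for $\gamma=(0,D,\beta,m)$, is the operator
\begin{equation}\label{eq:action}
(x_\gamma f)_c=Q^\beta y^m\Big(m+\frac{D\cdot c_2(X)}{12}-\beta\cdot(c+D)-\partial_D\Big)f_{c+D}.
\end{equation}
We say that it has \emph{index} $D$. By (T2), the rank $-1$ invariants for $w\gg0$, divided by the order of the torsion subgroup of $\operatorname{Pic}X$, form the vector $\bZ$ with entries
\[
Z_c=\pm\,Q^{-c^2/2}y^{-c^3/6}\;Z\big|_{Q^\beta\mapsto Q^\beta y^{c\cdot\beta}} .
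\]

Fix an integer $K>0$. We discard all operators, and all compositions of operators, whose total index $D$ has $a(D)>K$. For a positive integer $s$ let
\[
S_s=\prod_{t>s}\exp\Big(\sum_{d(\gamma)/a(\gamma)=t}\pm J(\gamma)\,x_\gamma\Big),
\]
with larger $t$ on the left. The signs are those of the wall-crossing formula and will play no role. The product converges by (\ref{eq:bog}). The next proposition says that $S_s$ accounts for the terms of $\bZ$ with large $m$.

\begin{prop}\label{prop:low}
For each $c\in N^1$ there is a constant $C$ such that, for all large $s$, every term of $(S_s^{-1}\bZ)_c$ of degree $d\le Ks$ satisfies $m\le2sd+Cs$.
\end{prop}

\begin{proof}
Implied constants may depend on $K$ and $c$. Call $v=(-1,-c-D,\beta,m)$ \emph{admissible} if $D$ is zero or effective, $K'=K-a(D)\ge0$, and $d(v)\le K's$. Only finitely many $D$ occur, so $\Pi(v)=(b_0,-d(v)/H^3)$ with $b_0=O(1)$. For $t\ge s$ let $\ell_t$ be the line of gradient $t$ through $\Pi(v)$. At $b=b_0+(K'+\frac12)/H^3$ its height is at least $s/2H^3$, so this point lies in $U$ for large $s$. Hence $\ell_t\cap U$ lies over an interval $(b_1,b_2)$ with
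\[
a_{b_1}(v)=(b_1-b_0)H^3<K'+\tfrac12,\qquad b_2=2t-b_1 .
\]

Suppose $E$ has class $v$ and is semistable on $\ell_t$. Then $b_1\ge b_0$, so $b_1=O(1)$ and $d(v)\ge-O(1)$. By (\ref{eq:ends}), $\cH^0$ of each semistable factor of $E$ is a torsion sheaf. So in any decomposition one factor has rank $-1$, and the others are slope semistable sheaves of slope $t$ with total $a\le K'$. The factor of rank $-1$ is again admissible. Conversely, a slope semistable sheaf of slope $t$ with $a\le K$ is semistable on $\ell_t$, because (\ref{eq:ends}) excludes factors of nonzero rank on $\ell_t$ and on the parallel lines above it.

The Joyce-Song formula therefore says that the invariants of admissible classes just above the lines $\ell_t$ are obtained from those just below by the factor of $S_s$ indexed by $t$. So a term $Q^\beta y^m$ of $(S_s^{-1}\bZ)_c$ with $d\le Ks$ can occur only if some object $E$ of class $(-1,-c,\beta,m)$ is semistable on $\ell_s$. It remains to bound $m$ for such an object.

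The sheaf $F=\cH^0(E)$ is torsion with $a(F)\le K$, and $L=\cH^{-1}(E)$ is a line bundle of class $c+\ch_1(F)$. There are finitely many possibilities for $L$, and $d(F)=d+O(1)$. Choose integers $i<b_1$ and $j>b_2$ with $i=O(1)$ and $j=2s+O(1)$. The points $\Pi(\O(i))$ and $\Pi(\O(j))$ lie above $\ell_s$, so comparing slopes gives
\[
\Hom(E,\O(i)[1])=0,\qquad\Hom(\O(j),E)=0 .
\]
By Serre duality the first equation says that $H^2(E(-i))=0$. Hence
\[
m-id+O(1)=\chi(E(-i))\le h^0(E(-i))\le h^0(F(-i))+O(1).
\]
For large $s$ we have $H^2(L(-j))=0$, so the second equation gives $H^0(F(-j))=0$.

In particular $F$ has no zero dimensional subsheaf. It is filtered by a sheaf of dimension one and at most $K$ slope semistable sheaves. Their slopes are at least $s$, since the last one is a quotient of $E$. Let $l\ge i$ and let $Y\in|H|$ be general. Each factor $F'$ satisfies $h^0(F'(-l)|_Y)\le d(F')+O(1)$. This is clear in dimension one, and in dimension two it is the Le Potier-Simpson estimate \cite[Theorem 3.3.1]{HL}. Thus
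\[
h^0(F(-l))-h^0(F(-l-1))\le h^0(F(-l)|_Y)\le d+O(1).
\]
Summing over $i\le l<j$ and using $|d|=O(s)$, we get $m\le2sd+O(s)$.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:key}

Let $A\in T(X)$, and suppose that some BPS divisor $D_0$ has $A\cdot D_0\cdot H<0$. Choose one for which $a_0=a(D_0)$ is least. Let $\mathcal D$ be the semigroup generated by the BPS divisors. By minimality,
\begin{equation}\label{eq:indec}
D_0\text{ is not a sum of two elements of }\mathcal D .
\end{equation}
We take $K=9a_0$, and we write $S$ for the sequence of operators $S_s$.

Fix a basis $D_1,\dots,D_\rho$ of $N^1$. Let $c_i$ be the coordinates of $c\in N^1$, and let $\partial_i=\partial_{D_i}$. By a \emph{first order operator} we mean one of the form
\[
(Wf)_c=\sum_{D\in\mathcal D,\ a(D)\le K}\Big(g_D+\sum_ih_{D,i}\,c_i+\sum_i\xi_{D,i}\,\partial_i\Big)f_{c+D}.
\]
It has finitely many \emph{coefficients} $g_D,h_{D,i},\xi_{D,i}$, which do not depend on $c$. The first order operators with coefficients in a $\Q$-algebra stable under the $\partial_i$ form a nilpotent Lie algebra, graded by the index $D$. By (\ref{eq:action}), $\log S_s$ is a first order operator with coefficients in $\cR$.

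We first divide out the finite set $\Delta_-=\{\beta\in\Delta:A\cdot\beta<0\}$. Put
\[
\Phi_c=\prod_{\beta\in\Delta_-}\prod_{j\ge1}(1-y^{-j}Q^\beta)^{(j+c\cdot\beta)\,n_{0,\beta}} .
\]
Then $\log\Phi_c$ is an affine function of $c$, and $\Psi_D=\Phi_{c+D}/\Phi_c$ does not depend on $c$. Let $\Phi$ multiply the entry $f_c$ by $\Phi_c$. It follows that $W\mapsto\Phi^{-1}W\Phi$ preserves first order operators, and that it multiplies $\xi_{D,i}$ by $\Psi_D$. We set
\[
\bZ'=\Phi^{-1}\bZ,\qquad S'=\Phi^{-1}S\Phi,\qquad\bV=S'^{-1}\bZ'=\Phi^{-1}S^{-1}\bZ .
\]
The exponent of $1-y^{-j}Q^\beta$ in $Z_c$ is $e_{j+c\cdot\beta,\,\beta}$. So (\ref{eq:product}) gives
\begin{equation}\label{eq:split}
Z'_c=r_c\,Z^+_c .
\end{equation}
Here $Z_c^+$ is the product of the factors with $\beta\notin\Delta_-$, so all of its terms have $A\cdot\beta\ge0$. The factor $r_c$ is a signed monomial times a finite product of integer powers of binomials $1-y^{-j}Q^\beta$.

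\begin{lem}\label{lem:faithful}
If $W$ is a first order operator with coefficients in $\cR$, not all zero, then $W\bZ'\ne0$.
\end{lem}

\begin{proof}
We have $Z'_c=\pm Q^{-c^2/2}y^{-c^3/6}(1+\text{terms of positive degree})$. For each index $D$ which occurs in $W$, let $e_D$ be the least degree of a term in its coefficients, and denote their parts of degree $e_D$ by a bar. The summand of $(W\bZ')_c$ of index $D$ has no terms of degree less than
\begin{equation}\label{eq:order}
e_D-\tfrac12H\cdot(c+D)^2 .
\end{equation}
Its part of this degree is a signed monomial times
\[
\bar g_D+\sum_i\bar h_{D,i}\,c_i-\frac12\sum_i\bar\xi_{D,i}\;D_i\cdot(c+D)^2 .
\]
By hard Lefschetz, the quadratic forms $c\mapsto D_i\cdot c^2$ are linearly independent, so this is a nonzero polynomial in $c$. Hard Lefschetz also shows that the difference of the numbers (\ref{eq:order}) for two distinct indices is a nonconstant affine function of $c$. So for $c$ outside a proper algebraic subset, the summands are nonzero and have distinct least degrees. Their sum is then nonzero.
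\end{proof}

Next we let $s$ tend to infinity. Let $\cF$ be the ring of sequences $(f_s)$ in $\cR$ whose degrees are bounded below uniformly in $s$. We identify sequences that agree for large $s$, and we regard $\cR$ as the subring of constant sequences. Define subsets of $\cF$ by requiring that, for some $C$ and all large $s$, every term $Q^\beta y^m$ of $f_s$ satisfies the following:
\[
\cP:\ A\cdot\beta\ge-C,\qquad\quad\cL:\ m\le2sd+Cs,\qquad\quad\cI_j:\ d\ge js-C .
\]
Then $\cP$ and $\cL$ are subrings, and the $\cI_j$ are ideals with $\cI_j\cI_k\subset\cI_{j+k}$. All of them are stable under the $\partial_i$ and under deleting terms.

The series $\Phi_c$, $\Psi_D$, $r_c$ and their inverses lie in $\cL$, since on their terms $m$ is bounded by a linear function of $d$. The coefficients of index $D$ in $\log S'$ lie in $\cI_{a(D)}$. Together with Proposition \ref{prop:low}, this shows that the entries of $\bV$ satisfy
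\begin{equation}\label{eq:V}
V_c\in\cL+\cI_K,\qquad V_c\equiv Z'_c\pmod{\cI_1}.
\end{equation}

Let $\cR_0\subset\cR$ be the subring of series which are congruent modulo $\cI_1$ to an element of $\cP\cap\cL$. It is stable under the $\partial_i$ and contains the Laurent polynomials. It also contains $Z_c^+$. Indeed $Z_c^+$ lies in $\cP$, and by (\ref{eq:split}) and (\ref{eq:V}) it lies in $\cL+\cI_1$. So deleting its terms of degree at least $s-C$, for a suitable $C$, leaves an element of $\cP\cap\cL$.

The entries of $W\bZ'$ are linear forms in the coefficients of $W$. By (\ref{eq:split}) the matrix of these forms has entries in the fraction field of $\cR_0$, and by Lemma \ref{lem:faithful} its columns are independent. Cramer's rule therefore gives, for each coefficient $z$ of $W$, an identity of linear forms
\begin{equation}\label{eq:cramer}
\delta\,z=\sum_c\mu_c\,(W\bZ')_c .
\end{equation}
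The sum is finite, $\delta\ne0$, and $\delta,\mu_c\in\cR_0$ do not depend on $W$.

To use (\ref{eq:cramer}) we must divide by $\delta$. Let $\Sigma$ be the set of elements of $\cP\cap\cL$ which are congruent modulo $\cI_1$ to a nonzero element of $\cR$. It is multiplicative because $\cR$ is a domain. Let
\[
B=\Sigma^{-1}\cF/\Sigma^{-1}\cI_K ,
\]
and let $\sP$, $\sL$ and $\sI_j$ be the images in $B$ of $\Sigma^{-1}\cP$, $\Sigma^{-1}\cL$ and $\Sigma^{-1}\cI_j$. The $\partial_i$ extend to $B$ and preserve these subsets. By (\ref{eq:split}) and (\ref{eq:V}), $\bZ'$ has entries in $\sP$ and $\bV$ has entries in $\sL$. For $j<K$ we have
\begin{equation}\label{eq:distrib}
\sI_j\cap(\sP+\sL+\sI_{j+1})=(\sI_j\cap\sP)+(\sI_j\cap\sL)+\sI_{j+1} .
\end{equation}
To see this, clear denominators and delete the terms of degree less than $js-C$ from the summands in $\cP$ and $\cL$.

Let $\g$ be the Lie algebra of first order operators over $B$ whose coefficients of index $D$ lie in $\sI_{a(D)}$. Since $\sI_K=0$, the compositions we agreed to discard are zero. So $\exp\g$ acts on vectors with entries in $B$, and $S'\in\exp\g$ sends $\bV$ to $\bZ'$. Let $\mathfrak p$, $\mathfrak l$ and $\g_j$ be the subalgebras of $\g$ whose coefficients lie in $\sP$, $\sL$ and $\sI_j$ respectively. Then $\g_1=\g$, $[\g,\g_j]\subset\g_{j+1}$ and $\g_K=0$.

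\begin{lem}\label{lem:factor}
There are $p\in\mathfrak p$ and $l\in\mathfrak l$ with $S'=e^pe^l$.
\end{lem}

\begin{proof}
We show by induction on $j\le K$ that $S'=e^pe^We^l$ with $p\in\mathfrak p$, $l\in\mathfrak l$ and $W\in\g_j$. For $j=1$ take $p=l=0$. Given such a factorization for some $j<K$, we have
\[
e^{-p}\bZ'=e^W(e^l\bV).
\]
The left side has entries in $\sP$. The vector $e^l\bV$ has entries in $\sL$ and is congruent to $\bZ'$ modulo $\sI_1$. Hence
\[
W\bZ'\equiv e^{-p}\bZ'-e^l\bV\pmod{\sI_{j+1}},
\]
and the entries of $W\bZ'$ lie in $\sP+\sL+\sI_{j+1}$.

These entries and the coefficients of $W$ lie in $\sI_j$. So (\ref{eq:cramer}) remains true modulo $\sI_{j+1}$ when we replace $\delta$ and $\mu_c$ by elements of $\cP\cap\cL$ congruent to them modulo $\cI_1$. The replacement for $\delta$ lies in $\Sigma$. It follows that every coefficient of $W$ lies in $\sP+\sL+\sI_{j+1}$.

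The coefficients of index $D$ with $a(D)>j$ already lie in $\sI_{j+1}$, and we split the others by (\ref{eq:distrib}). This gives $W\equiv p'+l'$ modulo $\g_{j+1}$, with $p'\in\mathfrak p\cap\g_j$ and $l'\in\mathfrak l\cap\g_j$. By the Campbell-Hausdorff formula $e^W=e^{p'}e^{W'}e^{l'}$ with $W'\in\g_{j+1}$, which completes the induction.
\end{proof}

We can now isolate the divisor $D_0$. Let $\Theta\in\cF$ be the sequence
\[
\Theta_s=\sum_{H\cdot\beta>sa_0}\pm J(0,D_0,\beta,m)\,Q^\beta y^m ,
\]
with the same signs as in $S_s$. By (\ref{eq:indec}), no bracket has a component of index $D_0$. So in this index $\log S'$ agrees with $p+l$, and by (\ref{eq:action}) its derivation part is $-\Psi_{D_0}\Theta\,\partial_{D_0}$. Therefore $\Psi_{D_0}\Theta\in\sP+\sL$. Clearing denominators, we find that
\[
u\,\Theta\in\cP+\cL+\cI_K
\]
for some $u\in\Sigma\,\Psi_{D_0}$. This contradicts the following lemma, which therefore finishes the proof of Theorem \ref{thm:key}.

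\begin{lem}
Suppose $u\in\cL$ is congruent modulo $\cI_1$ to a nonzero $u_\infty\in\cR$. Then $u\,\Theta\notin\cP+\cL+\cI_K$.
\end{lem}

\begin{proof}
Let the leading part of $u_\infty$ have degree $e_0$ and $y$-exponent $m_0$. For large $s$, every term of $u_s$ has degree $e_0+t$ with $t\ge0$ and satisfies
\begin{equation}\label{eq:u}
m\le m_0+3st .
\end{equation}
For $t$ larger than a constant this follows from $u\in\cL$. For bounded $t$ it holds because $u_s$ agrees with $u_\infty$ in those degrees.

Choose a class $(0,D_0,\beta,m)$ with nonzero invariant, say of degree $d_0$, and put $d_s=d_0+8a_0s$. Tensoring with $\O(8s)$ identifies the invariants in degree $d_0$ with those in degree $d_s$. So the part of $\Theta_s$ of degree $d_s$ is nonzero, and the terms of its leading part satisfy
\begin{equation}\label{eq:lead}
m=\frac{d_s^2}{2a_0}+O(1),\qquad\beta=8s\,D_0\cdot H+O(1).
\end{equation}
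The product of this leading part with that of $u_\infty$ is nonzero, and its terms also satisfy (\ref{eq:lead}).

The other contributions to $u_s\Theta_s$ in degree $d_s+e_0$ have smaller $m$. For $t=0$ this is clear. For $t\ge\frac12$, a term of $u_s$ of degree $e_0+t$ is paired with a term of $\Theta_s$ of degree $d_s-t>0$. By (\ref{eq:bog}) and (\ref{eq:u}) their product has
\[
m\le\frac{(d_s-t)^2}{2a_0}+3st+O(1)\le\frac{d_s^2}{2a_0}-t\Big(\frac{d_s}{2a_0}-3s\Big)+O(1),
\]
and $d_s/2a_0-3s=s+O(1)$.

So for all large $s$, the series $u_s\Theta_s$ has a term with
\[
d=8a_0s+O(1),\qquad m=32a_0s^2+O(s),\qquad A\cdot\beta=8s\,A\cdot D_0\cdot H+O(1).
\]
For any fixed $C$ and large $s$, such a term violates all three defining inequalities. It violates that of $\cI_K$ because $K=9a_0$, that of $\cL$ because $2sd=16a_0s^2+O(s)$, and that of $\cP$ because $A\cdot D_0\cdot H<0$.
\end{proof}

\end{document}
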